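\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\tor}{\mathbb{T}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\p}{\partial}
\newcommand{\ee}{\varepsilon}
\newcommand{\sgn}{\operatorname{sgn}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Antipeakon-peakon profiles and blow-up]{Antipeakon-Peakon Profiles and Blow-up\\ for the Okamoto-Sakajo-Wunsch equation\\ and the $b$-family}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
For the Okamoto-Sakajo-Wunsch (generalized Constantin-Lax-Majda) equation on the circle, we prove that smooth solutions blow up in finite time for every value $a<1$ of the advection parameter, as has been conjectured. The single datum $-\sin x$ serves for all such $a$. The proof treats the solution as a nested family of antipeakon-peakon pairs. A first integral bounds their momentum from below in terms of a gap, and the gap closes in finite time. The same mechanism produces blow-up for the $b$-family of peakon equations whenever $b<-1$, and on the line it does so for profiles with no symmetry. We also prove global existence for $-1\le b<0$. It follows that, on the line and on the circle, all smooth solutions of the $b$-family are global if and only if $-1\le b\le 1$. Global regularity of the Okamoto-Sakajo-Wunsch equation for $a\ge1$ is not settled here.
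\end{abstract}

\maketitle

\section{Introduction and Results}
\label{sec:1}

We study the Cauchy problem for the Okamoto-Sakajo-Wunsch equation (OSW) on the circle $\tor=\rr/2\pi\zz$,
\begin{align}
\label{OSW}
&\omega_t+a\,v\,\omega_x=v_x\,\omega,\qquad v_x=H\omega,\qquad \int_\tor v\,dx=0,\\
\label{OSW-data}
&\omega(x,0)=\omega_0(x),\qquad x\in\tor,
\end{align}
where $a\in\rr$ and $H$ is the Hilbert transform, normalized by $H\sin=-\cos$. We also study the $b$-family of peakon equations on the line and the circle,
\begin{equation}
\label{b-eq}
m_t+u\,m_x+b\,u_x\,m=0,\qquad m=u-u_{xx},\qquad u(x,0)=u_0(x).
\end{equation}
For each of them we show that a momentum which is negative to the left of a point and positive to its right can produce a singularity in finite time. We call such a configuration an \emph{antipeakon-peakon profile}.

\medskip
Both problems are locally well-posed. If $\omega_0\in H^1(\tor)$ has mean zero, then OSW has a unique maximal solution $\omega\in C([0,T);H^1)\cap C^1([0,T);L^2)$. It is smooth if $\omega_0$ is smooth, and
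\begin{equation}
\label{BKM}
T<\infty\quad\Longrightarrow\quad\int_0^T\|v_x(t)\|_{L^\infty}\,dt=\infty
\end{equation}
(see \cite{osw}). For \eqref{b-eq}, by \emph{smooth data} we mean $u_0$ in the Schwartz class $\mathcal S(\rr)$ or in $C^\infty(\tor)$. Such data have a unique maximal solution, which belongs to $C^1([0,T);H^s)$ for every $s$, and
\begin{equation}
\label{b-cont}
T<\infty\quad\Longrightarrow\quad\sup_{t<T}\|u(t)\|_{W^{1,\infty}}=\infty
\end{equation}
(see \cite{ey}, \cite{glt}, \cite{es}). In both cases we call $T$ the lifespan.

\medskip
Equation \eqref{OSW} was introduced in \cite{osw} as a model for the competition between advection and vortex stretching in the 3D Euler equations. It contains the equations of Constantin, Lax and Majda \cite{clm} ($a=0$), of De Gregorio \cite{dg} ($a=1$), and of C\'ordoba, C\'ordoba and Fontelos \cite{ccf} ($a=-1$). It is conjectured that stretching wins, so that some smooth solutions blow up, for every $a<1$. See \cite{ch21} for this statement and \cite{lss} for numerical evidence.

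For $a<0$ advection helps stretching, and blow-up on the line was proved by Castro and C\'ordoba \cite{cc}. For $a>0$ the two effects oppose each other, and earlier proofs go through self-similar profiles. Elgindi and Jeong \cite{ej} and Chen, Hou and Huang \cite{chh} treated small $a$, and \cite{chh} also treats $a=1$ on the line. Values near $1/2$ were studied in \cite{ch20}, \cite{lss}. Huang, Qin, Wang and Wei \cite{hqww} constructed exact self-similar solutions on the line for all $a\le1$, with profiles that are smooth in the interior of their supports. The periodic problem is different, since a solution cannot spread to infinity. There, Chen \cite{ch21} proved blow-up for $a$ slightly smaller than $1$. To our knowledge, the earlier results on the circle for positive $a$ are confined to neighborhoods of $0$, $1/2$ and $1$. Our first theorem covers the whole conjectured range.

\begin{theorem}
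\label{thm-OSW}
Let $\omega_0\in H^1(\tor)$ be odd, with $\omega_0\le0$ on $(0,\pi)$.

\smallskip\noindent
{\rm (i)} If $a<1$, $\omega_0$ is smooth and $\omega_0'(0)\neq0$, then the solution of \eqref{OSW}--\eqref{OSW-data} has a finite lifespan. In particular, the solution with $\omega_0=-\sin x$ blows up for every $a<1$.

\smallskip\noindent
{\rm (ii)} If $0<a\le1$ and $|\omega_0|^{-a}$ is integrable on $(0,L)$ for some $L\in(0,\pi]$, then
\begin{equation}
\label{OSW-life}
T\le C_L\Big(\frac{9}{L^2}\int_0^L(L-x)\,|\omega_0(x)|^{-a}\,dx\Big)^{1/a},
\end{equation}
where $C_L$ depends only on $L$.
\end{theorem}

Part (i) fails at $a=1$, where $-\sin x$ is a steady state. In fact, Chen \cite{ch23} proved that for $a=1$ all data with the above symmetry and sign are global if $\omega_0/x$ is bounded. He also constructed, for each $\alpha<1$, data in $C^\alpha$ that blow up. Part (ii) narrows the gap between these two results to a logarithm. For example, the De Gregorio solution with
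\[
\omega_0(x)=-\sin x\cdot\log^\theta\big(e/|\sin(x/2)|\big),\qquad\theta>1,
\]
blows up, although this datum belongs to $C^\alpha$ for all $\alpha<1$.

\medskip
We turn to the $b$-family, which was introduced in \cite{dhh}, \cite{hs} and contains the Camassa-Holm ($b=2$) and Degasperis-Procesi ($b=3$) equations. Wave breaking for $b>1$ has been studied extensively (see \cite{ey}, \cite{glt}), and for $b=2$ and $b=3$ the data that break have been characterized by McKean \cite{mc} and by Luo, Ye and Yin \cite{lyy}. Global existence is known for $0\le b\le1$ and for the values $b=-1/(2n)$, $n=1,2,\dots$ (see \cite{ey}). Peakon pairs have been used to prove ill-posedness at low regularity, for $b>1$ in \cite{hgh} and for $b<1$ in \cite{nov}. We know of no earlier proof that a smooth solution blows up for a negative value of $b$. The next theorem decides the question for every $b$.

\begin{theorem}
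\label{thm-b}
On the line and on the circle, all solutions of \eqref{b-eq} with smooth data are global if and only if $-1\le b\le1$.
\end{theorem}

The threshold $b=-1$ also occurs for the generalized Proudman-Johnson equation, where $m=-u_{xx}$ and an explicit solution formula is available (see \cite{ss}). We use no such formula. On the line we need no symmetry either.

\begin{theorem}
\label{thm-asym}
Let $b<-1$, $u_0\in\mathcal S(\rr)$ and $m_0=u_0-u_0''$.

\smallskip\noindent
{\rm (i)} Assume that $(x-x_0)m_0(x)\ge0$ for all $x$, and that $m_0$ vanishes at $x_0$ to finite order $k<|b|$. Then the solution of \eqref{b-eq} has a finite lifespan.

\smallskip\noindent
{\rm (ii)} If $|m_0|^{1/(2|b|)}\in H^1(\rr)$, then the solution is global and $m$ is bounded uniformly in time.
\end{theorem}

Thus, for odd $k$, the solution with $m_0=x^ke^{-x^2}$ blows up if $k<|b|$ and is global if $k>|b|$. We do not treat the case $k=|b|\ge3$.

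\medskip
Our method has a parallel in the work of Himonas, Holliman and Kenig \cite{hhk} on the Novikov equation. They start from an asymmetric antipeakon-peakon pair and pass to the gap $q$ between the peaks and to the product of the momenta. First integrals express the momenta through $q$. The resulting equation for $q$ is then compared with one of the type $q'=-cq^r$, $r<1$, whose solutions reach zero in finite time. Our estimates take a similar form for a continuum of pairs, and in Section \ref{sec:5} we follow these authors in reducing an asymmetric profile to a single gap. One difference is the choice of the gap. Here the particles move \emph{apart}, and what collide are the initial positions of the particles that occupy two given places at time $t$.

Several other ingredients are not ours. The conserved density $|m|^{1/b}$ and the functional $E$ of Section \ref{sec:6} go back to Degasperis, Holm and Hone \cite{dhh}. Related invariants of the De Gregorio equation appear in Jia, Stewart and \v Sver\'ak \cite{jss} and in Lei, Liu and Ren \cite{llr}. The quantities $u\pm u_x$ are a standard tool in wave breaking (see \cite{mc}, \cite{br}). The cases $a\le0$ of Theorem \ref{thm-OSW} and $b\ge0$ of Theorem \ref{thm-b} follow known arguments, and we include short proofs so that the statements are complete.

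\medskip
The plan of the paper is the following. In Section \ref{sec:2} we put both equations in a common form and derive the bound of the momentum by the gap. In Section \ref{sec:3} we prove that the gap of an odd profile closes in finite time (see Proposition \ref{prop-odd}), and in Section \ref{sec:4} we deduce Theorem \ref{thm-OSW}. Section \ref{sec:5} treats asymmetric profiles. Section \ref{sec:6} contains the global existence results, and Section \ref{sec:7} completes the proof of Theorem \ref{thm-b}.

\section{Antipeakon-peakon profiles and their first integral}
\label{sec:2}

For motivation only, consider the 2-peakon $u=p\,(e^{-|x-q/2|}-e^{-|x+q/2|})$ with $p,q>0$. It solves \eqref{b-eq} if
\[
q'=2p(1-e^{-q}),\qquad p'=(1-b)p^2e^{-q},
\]
and this gives $p=C(1-e^{-q})^{(1-b)/2}$. When $b<0$ the peaks separate and gain momentum, but the gain saturates once $q$ is of order one. A smooth profile contains narrower and narrower pairs, each of which is stretched by those outside it. We will see that for $b<-1$ infinitely many of them can be driven out in finite time.

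\medskip\noindent
{\bf A common form of the equations.} Let $\ell=\infty$ on the line and $\ell=\pi$ on the circle. We consider
\begin{equation}
\label{gen}
m_t+um_x+bu_xm=0,\qquad u=K*m,
\end{equation}
where the kernel $K$ is even, locally integrable, and continuous and strictly decreasing on $(0,\ell)$. The $b$-family corresponds to $K=G$, where
\begin{equation}
\label{G}
G(x)=\tfrac12e^{-|x|}\ \text{ on }\rr,\qquad
G(x)=\frac{\cosh(\pi-|x|)}{2\sinh\pi}\ \text{ on }\tor,\quad |x|\le\pi.
\end{equation}
For OSW we have $v=K_0*(-\omega)$ with $K_0(x)=-\frac1\pi\log|2\sin(x/2)|$. Hence for $a>0$ it takes the form \eqref{gen} with
\begin{equation}
\label{dict}
m=-\omega,\qquad u=av,\qquad K=aK_0,\qquad b=-1/a.
\end{equation}
The range $0<a<1$ becomes $b<-1$.

We say that a solution of \eqref{gen} is \emph{regular} on $[0,T)$ if $m$, $u$ and $u_x$ are continuous, and are bounded on compact time intervals. The solutions described in Section \ref{sec:1} are regular. For a regular solution, the flow
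\[
\p_t\eta(\xi,t)=u(\eta(\xi,t),t),\qquad\eta(\xi,0)=\xi,
\]
is an increasing $C^1$ diffeomorphism at each time. We call $\xi$ the \emph{label} of the particle at $\eta(\xi,t)$. With $J=\p_\xi\eta$ we have $\p_tJ=u_x(\eta,t)J$, and solving \eqref{gen} along the flow gives
\begin{equation}
\label{transport}
m(\eta(\xi,t),t)=m_0(\xi)\,J(\xi,t)^{-b}.
\end{equation}
In particular, each particle keeps the sign of its momentum.

\medskip\noindent
{\bf The first integral.} For $b<0$ we put
\[
\beta\doteq-b>0,\qquad\rho\doteq|m|^{-1/\beta}\in(0,\infty],\qquad\rho_0\doteq|m_0|^{-1/\beta}.
\]
Then \eqref{transport} reads $\rho(\eta,t)J=\rho_0$. Therefore
\begin{equation}
\label{mass}
\int_{\eta(\xi_1,t)}^{\eta(\xi_2,t)}\rho(x,t)\,dx=\int_{\xi_1}^{\xi_2}\rho_0(\xi)\,d\xi,\qquad\xi_1<\xi_2.
\end{equation}
The right-hand side measures the gap between two labels. Across a simple zero of $m_0$ it is finite exactly when $\beta>1$. The next lemma says that an interval filled by labels with a small gap carries a large momentum.

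\begin{lemma}[Momentum in terms of the gap]
\label{lem-jensen}
Let $I$ be a bounded interval of positive length $|I|$ on which $\rho(\cdot,t)$ is integrable. Then
\[
\int_I|m|\,dx\ge|I|^{1+\beta}\Big(\int_I\rho\,dx\Big)^{-\beta}.
\]
\end{lemma}

\noindent{\bf Proof.} We have $|m|=\rho^{-\beta}$, and $s\mapsto s^{-\beta}$ is convex on $(0,\infty)$. Apply Jensen's inequality with the measure $dx/|I|$. \qed

\medskip
We also need the following elementary form of the comparison argument in \cite{hhk}.

\begin{lemma}[Zero of the gap]
\label{lem-zero}
Let $q$ be positive and locally Lipschitz on $[0,T)$, and assume that $q'\le-cq^r$ almost everywhere, with $c>0$ and $r<1$. Then
\[
T\le\frac{q(0)^{1-r}}{c\,(1-r)}.
\]
\end{lemma}

\noindent{\bf Proof.} The function $q^{1-r}$ is positive and its derivative is at most $-c(1-r)$. \qed

\section{Collision and lifespan for odd profiles}
\label{sec:3}

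\begin{proposition}[Lifespan of odd profiles]
\label{prop-odd}
Let $b=-\beta\le-1$, and let $m$ be a regular solution of \eqref{gen} on $[0,T)$, on the line or the circle, which is odd in $x$. Assume that $m_0\ge0$ on $(0,\ell)$, and that $\rho_0$ is integrable on $(0,L)$ for some finite $L\in(0,\ell]$. Then
\begin{equation}
\label{odd-life}
T\le\frac1{\beta\kappa}\Big(\frac9{L^2}\int_0^L(L-x)\rho_0(x)\,dx\Big)^\beta,
\qquad\kappa\doteq K(L/3)-K(2L/3)>0.
\end{equation}
\end{proposition}

\noindent{\bf Proof.} The velocity is odd, so the flow fixes $0$, and on the circle it also fixes $\pi$. By \eqref{transport} we have $m(\cdot,t)\ge0$ on $(0,\ell)$ for all $t<T$.

\medskip\noindent
{\bf Lower bound for the velocity.} Since $m$ is odd,
\begin{equation}
\label{odd-kernel}
u(x,t)=\int_0^\ell\big[K(x-y)-K(x+y)\big]m(y,t)\,dy.
\end{equation}
For $x,y\in(0,\ell)$, the distance from $x+y$ to the origin, measured on the line or on the circle, is larger than $|x-y|$. So the bracket in \eqref{odd-kernel} is positive. Consequently
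\begin{equation}
\label{outflow}
u\ge0\ \text{ on }(0,\ell),\qquad\eta(\xi,t)\ge\xi\ \text{ for }\xi\in(0,\ell).
\end{equation}
Let $I=[L/3,2L/3]$. If $x,y\in I$, then $|x-y|\le L/3$, while the distance from $x+y$ to the origin is at least $2L/3$. On the circle this uses $L\le\pi$. Therefore
\begin{equation}
\label{u-low}
u(x,t)\ge\kappa\int_Im(y,t)\,dy,\qquad x\in I.
\end{equation}

\medskip\noindent
{\bf Deriving the inequality for the gap.} We define
\begin{equation}
\label{gap}
q(t)\doteq\int_0^L(L-x)\rho(x,t)\,dx=\int_0^L\big(L-\eta(\xi,t)\big)_+\,\rho_0(\xi)\,d\xi.
\end{equation}
The two expressions agree by \eqref{mass}, because by \eqref{outflow} every particle in $(0,L)$ has its label in $(0,L)$. In view of \eqref{mass}, $q(t)$ is the integral over $x\in(0,L)$ of the gap between the labels of the particles at $0$ and at $x$.

The first expression in \eqref{gap} shows that $q(t)>0$. The second shows that $q$ is finite and locally Lipschitz. At each time at most one label satisfies $\eta(\xi,t)=L$, so we may differentiate under the integral sign by dominated convergence. This gives
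\[
q'(t)=-\int_{\{0<\eta(\xi,t)<L\}}u(\eta(\xi,t),t)\,\rho_0(\xi)\,d\xi=-\int_0^Lu\rho\,dx.
\]
Let $\mu(t)=\int_I\rho\,dx$. Since $L-x\ge|I|$ on $I$, we have $0<\mu\le q/|I|$. Using \eqref{outflow}, \eqref{u-low} and Lemma \ref{lem-jensen}, we get
\[
q'\le-\int_Iu\rho\,dx\le-\kappa\,\mu\int_Im\,dx\le-\kappa\,|I|^{1+\beta}\mu^{1-\beta}.
\]
As $\beta\ge1$, we may replace $\mu$ by its upper bound $q/|I|$, and we arrive at
\[
q'\le-\kappa\,(L/3)^{2\beta}\,q^{1-\beta}.
\]
Lemma \ref{lem-zero} with $r=1-\beta$ now gives \eqref{odd-life}. \qed

\medskip\noindent
{\bf Remark.} Only the monotonicity of $K$ was used. So Proposition \ref{prop-odd} applies equally to regular odd solutions of OSW on the line with compactly supported $\omega$, for which $K=-\frac a\pi\log|x|$.

\section{Blow-up for the Okamoto-Sakajo-Wunsch equation}
\label{sec:4}

We now prove Theorem \ref{thm-OSW}. Equation \eqref{OSW} is invariant under $\omega(x,t)\mapsto-\omega(-x,t)$, so by uniqueness the solution is odd. We write $m=-\omega$.

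\medskip\noindent
{\bf The case $0<a\le1$.} We apply Proposition \ref{prop-odd} with the identifications \eqref{dict}. Here $\beta=1/a\ge1$ and $\rho_0=|\omega_0|^{-a}$. Moreover $\beta\kappa=K_0(L/3)-K_0(2L/3)$ depends only on $L$. Thus \eqref{odd-life} is the estimate \eqref{OSW-life}, and part (ii) is proved.

If $\omega_0$ is smooth and $\omega_0'(0)\ne0$, then $|\omega_0(x)|\ge cx$ on some interval $(0,L)$. For $a<1$ the function $|\omega_0|^{-a}$ is therefore integrable on $(0,L)$. This proves part (i) for $0<a<1$.

\medskip\noindent
{\bf The case $a\le0$.} We carry the argument of \cite{cc} over to the circle. The solution is smooth and satisfies $m_t+avm_x=v_xm$. Integrating along the flow of $av$, which fixes $0$ and $\pi$, shows that $m\ge0$ on $(0,\pi)$. Let
\[
\varphi(x)=\cot(x/2),\qquad V(t)=\int_0^\pi\varphi\,m\,dx,\qquad\text{so that }V(0)>0.
\]
Both $m$ and $v$ vanish at $0$ and $\pi$. Hence an integration by parts gives
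\begin{equation}
\label{V-eq}
V'=(1+a)\int_0^\pi\varphi\,v_x\,m\,dx+a\int_0^\pi\varphi'\,v\,m\,dx.
\end{equation}
With $X=\tan(x/2)$ and $Y=\tan(y/2)$ we have $\varphi(x)=1/X$ and
\[
v(x)=\int_0^\pi\mathcal K(x,y)m(y)\,dy,\qquad\mathcal K(x,y)=\frac1\pi\log\Big|\frac{X+Y}{X-Y}\Big|.
\]
For $x\ne y$ we compute
\[
\varphi(x)\p_x\mathcal K+\varphi(y)\p_y\mathcal K
=\frac1{\pi(Y^2-X^2)}\Big[\frac{(1+X^2)Y}{X}-\frac{(1+Y^2)X}{Y}\Big]=\frac1{\pi XY}.
\]
We write $v_x$ as a principal value, symmetrize the double integral over $|x-y|>\ee$, and let $\ee\to0$. The limit is justified because $\varphi m$ is bounded and the truncated principal values converge boundedly. We obtain
\begin{equation}
\label{V-1}
\int_0^\pi\varphi\,v_x\,m\,dx=\frac{V^2}{2\pi}.
\end{equation}
Next, $-\varphi'(x)\ge1/(2X^2)$, and for $X<Y$ we have $\mathcal K\ge2X/(\pi Y)$. Hence
\[
-\tfrac12\big[\varphi'(x)+\varphi'(y)\big]\mathcal K(x,y)\ge\frac1{2\pi XY}
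\]
for $X<Y$, and by symmetry for all $X\ne Y$. Since $m\ge0$, it follows that
\begin{equation}
\label{V-2}
-\int_0^\pi\varphi'\,v\,m\,dx\ge\frac{V^2}{2\pi}.
\end{equation}
Substituting \eqref{V-1} and \eqref{V-2} into \eqref{V-eq} and using $a\le0$, we find $V'\ge V^2/(2\pi)$. Therefore $T\le2\pi/V(0)$. This completes the proof of Theorem \ref{thm-OSW}. \qed

\section{Asymmetric profiles on the line}
\label{sec:5}

In this section we prove part (i) of Theorem \ref{thm-asym}. Without symmetry, the point where $m$ changes sign moves, and it may compress the particles ahead of it. We therefore work with a product of two one-sided quantities, in which this drift cancels.

We may take $x_0=0$. Choose $\delta>0$ such that $|m_0(\xi)|\ge c|\xi|^k$ for $|\xi|\le\delta$. Since $k<\beta$,
\begin{equation}
\label{R}
R(\xi)\doteq\int_{-\xi}^\xi\rho_0\le C\xi^{1-k/\beta},\qquad0<\xi\le\delta.
\end{equation}
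Let $z(t)=\eta(0,t)$. By \eqref{transport}, $m\le0$ to the left of $z(t)$ and $m\ge0$ to its right. For $\xi>0$ we set
\[
d_+(\xi,t)=\eta(\xi,t)-z(t),\qquad d_-(\xi,t)=z(t)-\eta(-\xi,t),
\]
\[
\Delta_\pm=e^{\pm z}\big(e^{d_\pm}-1\big),\qquad Q=\Delta_+\Delta_-=\big(e^{d_+}-1\big)\big(e^{d_-}-1\big).
\]

\begin{lemma}[One-sided expansion]
\label{lem-exp}
We have $\p_t\Delta_\pm\ge0$. Moreover, there is $c_0>0$, depending only on $\delta$ and $\beta$, with the following property for either choice of sign. If $0<\zeta\le\delta$ and $d_\pm(\zeta,t)\ge\delta$, then
\[
\p_t\log\Delta_\pm(\xi,t)\ge c_0\,R(\zeta)^{-\beta}\qquad\text{for all }0<\xi\le\zeta.
\]
\end{lemma}

\noindent{\bf Proof.} The symmetry $u(x,t)\mapsto-u(-x,t)$ of \eqref{b-eq} preserves our hypotheses and exchanges the two signs, so it is enough to consider $\Delta_+=e^{\eta}-e^z$. From \eqref{G},
\[
\lambda(x)\doteq(u+u_x)(x,t)=\int_x^\infty e^{x-y}m(y,t)\,dy,
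\]
which is nonnegative for $x\ge z$. Since
\[
\p_t\Delta_+=e^{\eta}u(\eta,t)-e^zu(z,t)=\int_z^{\eta}e^x\lambda(x)\,dx,
\]
we see that $\p_t\log\Delta_+(\xi,t)$ is the average of $\lambda$ over $[z,z+d]$, where $d=d_+(\xi,t)$, with respect to the measure $e^xdx$. This proves the first claim.

Now let $D=d_+(\zeta,t)\ge\delta$ and $\xi\le\zeta$, so that $d\le D$. If $z\le x\le z+D-\delta/2$, then the interval $[x,x+\delta/2]$ is filled by particles with labels in $[0,\zeta]$. By \eqref{mass}, the integral of $\rho$ over it is at most $R(\zeta)$. Lemma \ref{lem-jensen} gives
\[
\lambda(x)\ge e^{-\delta/2}(\delta/2)^{1+\beta}R(\zeta)^{-\beta}.
\]
Such points $x$ make up a fraction of $[z,z+d]$, in the measure $e^xdx$, which equals
\[
\frac{e^{\min(d,\,D-\delta/2)}-1}{e^d-1}\ge\frac{e^{D-\delta/2}-1}{e^D-1}\ge\frac{e^{\delta/2}-1}{e^\delta-1}.
\]
As $\lambda\ge0$ on the rest of the interval, the second claim follows. \qed

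\medskip\noindent
{\bf Proof of Theorem \ref{thm-asym}(i).} At each time $t<T$, the function $Q(\cdot,t)$ is continuous and increases strictly from $0$ to $\infty$. So we can define the gap $q(t)>0$ by
\[
Q(q(t),t)=(e^\delta-1)^2.
\]
Then $q(0)=\delta$. By Lemma \ref{lem-exp}, $Q$ is nondecreasing in $t$, so $q$ is nonincreasing. Also, at least one of the two distances $d_\pm(q(t),t)$ is at least $\delta$. We apply Lemma \ref{lem-exp} with $\zeta=q(t)$ on that side, use $\p_t\Delta_\pm\ge0$ on the other side, and insert \eqref{R}. This gives a constant $c_1>0$ such that
\begin{equation}
\label{Q-rate}
\p_t\log Q(\xi,t)\ge2c_1\,q(t)^{k-\beta},\qquad0<\xi\le q(t).
\end{equation}
Fix $t<T$ and take $\xi=q(t)$. Since $q$ is nonincreasing, \eqref{Q-rate} holds for this label at all earlier times. Integrating, and using $Q(\xi,0)=(e^\xi-1)^2\ge\xi^2$, we obtain
\[
q(t)\le\bar q(t)\doteq(e^\delta-1)\exp\Big(-c_1\int_0^tq(\tau)^{k-\beta}\,d\tau\Big).
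\]
The function $\bar q$ is positive and locally Lipschitz on $[0,T)$. Since $k<\beta$, it satisfies
\[
\bar q\,'=-c_1\,q^{k-\beta}\,\bar q\le-c_1\,\bar q^{\,1+k-\beta}
\]
almost everywhere. Lemma \ref{lem-zero} with $r=1+k-\beta<1$ yields
\[
T\le\frac{(e^\delta-1)^{\beta-k}}{c_1(\beta-k)}.\qed
\]

\section{Global solutions for $-1\le b\le1$}
\label{sec:6}

In this section $u$ solves \eqref{b-eq} with smooth data, on the line or the circle. On the line, all derivatives of $\eta-\xi$ are bounded and $J$ is bounded below on compact time intervals. So \eqref{transport} shows that $m(t)$, and hence $u(t)$, stays in $\mathcal S(\rr)$. Since $G$ and $G'$ are integrable and bounded, we have
\[
\|u\|_{W^{1,\infty}}\le C\|m\|_{L^p}\quad(1\le p\le\infty),\qquad\|u_x\|_{L^\infty}\le\|m\|_{L^\infty}.
\]
By \eqref{b-cont}, a solution is therefore global if some $L^p$ norm of $m$ is bounded on bounded time intervals.

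\medskip\noindent
{\bf The case $0\le b\le1$.} By \eqref{transport}, the norm $\|m\|_{L^{1/b}}$ is conserved, where $1/b=\infty$ if $b=0$. So the solution is global.

\medskip
For negative $b$ we use a quadratic form. Given $\psi_0\in H^1$, we define $\psi$ and $E$ by
\[
\psi(\eta(\xi,t),t)=\psi_0(\xi)J(\xi,t)^{1/2},\qquad E(t)=\int\big(4\psi_x^2+\psi^2\big)\,dx.
\]
We fix $C_0\ge1$ such that $\|\psi\|_{L^\infty}^2\le C_0E$.

\begin{lemma}[Evolution of $E$]
\label{lem-E}
For every $\psi_0\in H^1$ we have $E'(t)=2\int m_x\psi^2\,dx$.
\end{lemma}

\noindent{\bf Proof.} The map $\psi_0\mapsto\psi(t)$ is bounded on $H^1$, locally uniformly in $t$. So it suffices to prove the time-integrated identity for smooth, compactly supported $\psi_0$. In that case
\[
\psi_t+u\psi_x=\tfrac12u_x\psi,\qquad\psi_{xt}+u\psi_{xx}=-\tfrac12u_x\psi_x+\tfrac12u_{xx}\psi.
\]
It follows that
\[
\frac d{dt}\int\psi^2=2\int u_x\psi^2=-4\int u\psi\psi_x,\qquad\frac d{dt}\int\psi_x^2=\int u_{xx}\psi\psi_x.
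\]
Hence $E'=-4\int m\psi\psi_x=2\int m_x\psi^2$. \qed

\begin{proposition}[Bounded momentum]
\label{prop-bdd}
Let $b=-\beta<0$. If $|m_0|^{1/(2\beta)}\in H^1$, then the solution is global and $m$ is bounded uniformly in time. This hypothesis holds for all smooth data when $\beta<1$.
\end{proposition}

\noindent{\bf Proof.} Take $\psi_0=|m_0|^{1/(2\beta)}$. By \eqref{transport} we have $\psi^2=|m|^{1/\beta}$. Then $m_x\psi^2$ is an exact derivative, so $E$ is constant by Lemma \ref{lem-E}. Therefore $\|m(t)\|_{L^\infty}\le(C_0E(0))^\beta$.

Now let $p=1/\beta>1$. Clearly $|m_0|^{p/2}\in L^2$. For $0<\ee\le1$ put $f_\ee=(m_0^2+\ee)^{p/4}$ and $P_\ee(y)=\int_0^y(s^2+\ee)^{p/2-1}ds$. Then
\[
\int(f_\ee')^2\le\frac{p^2}4\int(m_0')^2P_\ee'(m_0)=-\frac{p^2}4\int m_0''\,P_\ee(m_0).
\]
Since $p-2>-1$, the functions $P_\ee$ are bounded on the range of $m_0$, uniformly in $\ee$. Thus $f_\ee'$ is bounded in $L^2$. Letting $\ee\to0$ shows that $|m_0|^{p/2}\in H^1$. \qed

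\medskip
Proposition \ref{prop-bdd} proves part (ii) of Theorem \ref{thm-asym}, as well as global existence for $-1<b<0$. When $b=-1$, the corresponding $E$ diverges logarithmically at each simple zero of $m_0$. The coefficient of this divergence turns out to be conserved, and it controls the lifespan.

\begin{proposition}[The endpoint]
\label{prop-end}
If $b=-1$, then every solution with smooth data is global.
\end{proposition}

\noindent{\bf Proof.} Here \eqref{transport} reads $m(\eta,t)=m_0J$.

\medskip\noindent
{\bf A conserved quantity.} Let
\[
Z(m)\doteq-\int m_{xx}\,\sgn(m)\,dx,\qquad\sgn(0)=0.
\]
A component $(x_1,x_2)$ of the set $\{m\ne0\}$ contributes $|m_x(x_1)|+|m_x(x_2)|$ to $Z$, where an infinite endpoint contributes zero. If $m$ has no zero, then $Z=0$. Differentiating $m(\eta,t)=m_0J$ shows that $m_x(\eta(\xi,t),t)=m_0'(\xi)$ whenever $m_0(\xi)=0$. Since the flow maps components onto components, $Z=Z(m(t))$ is a nonnegative constant.

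\medskip\noindent
{\bf Truncating the functional.} For $0<\ee<1/2$ we take
\[
\psi_0=\frac{m_0}{\max(|m_0|,\ee)^{1/2}}\in H^1,\qquad g_0=\min\big(|m_0|/\ee,\,1\big).
\]
Then $\psi_0^2=|m_0|g_0$. Hence $\psi^2=|m|g$, where $g(\eta,t)=g_0$. Since $|m_0|(1-g_0)\le\ee$, we get
\begin{equation}
\label{m-E}
\|m\|_{L^\infty}\le C_0E+\ee\|J\|_{L^\infty}.
\end{equation}
By Lemma \ref{lem-E},
\[
E'=\int(m|m|)_x\,g\,dx=-\int m|m|\,g_x\,dx=-\int J^2\,m_0|m_0|\,g_0'\,d\xi.
\]
Almost everywhere, $|g_0'|\le|m_0'|/\ee$, and $g_0'=0$ where $|m_0|\ge\ee$. Therefore
\begin{equation}
\label{E-rate}
|E'|\le\ee\,\|J\|_{L^\infty}^2\,\|m_0'\|_{L^1}.
\end{equation}

To estimate $E(0)$, let $F_\ee$ be the odd Lipschitz function with $F_\ee(y)=4y/\ee$ for $0\le y\le\ee$ and $F_\ee(y)=4+\log(y/\ee)$ for $y\ge\ee$. Then
\[
\int4(\psi_0')^2=\int(m_0')^2F_\ee'(m_0)=-\int m_0''\,F_\ee(m_0),\qquad\int\psi_0^2\le\|m_0\|_{L^1}.
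\]
As $\ee\to0$, the quotient $F_\ee(m_0)/\log(1/\ee)$ converges boundedly to $\sgn(m_0)$. So
\begin{equation}
\label{E0}
\lim_{\ee\to0}\frac{E(0)}{\log(1/\ee)}=Z.
\end{equation}

\medskip\noindent
{\bf A uniform time step.} We claim that $T>t_0\doteq1/\big(4C_0(Z+1)\big)$. Suppose that $T\le t_0$, and note that $t_0<1$. By \eqref{E0}, we can fix $\ee$ so small that
\[
C_0\big(E(0)+\|m_0'\|_{L^1}\big)+1\le C_0(Z+1)\log(1/\ee).
\]
On any interval $[0,t]\subset[0,T)$ where $\|J\|_{L^\infty}\le\ee^{-1/2}$, the estimates \eqref{m-E} and \eqref{E-rate} give
\begin{equation}
\label{m-log}
\|u_x\|_{L^\infty}\le\|m\|_{L^\infty}\le C_0(Z+1)\log(1/\ee).
\end{equation}
Since $\p_tJ=u_x(\eta,t)J$ and $t\le t_0$, this improves the bound on $J$ to $\|J\|_{L^\infty}\le\ee^{-1/4}$. By continuity, \eqref{m-log} holds on all of $[0,T)$. This contradicts \eqref{b-cont} and proves the claim.

The time $t_0$ depends only on the conserved quantity $Z$. Applying the claim to the smooth data $u(t)$, we get $T-t>t_0$ for every $t<T$. Hence $T=\infty$. \qed

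\section{Blow-up for $|b|>1$}
\label{sec:7}

It remains to give, for each $b$ with $|b|>1$, smooth data with finite lifespan. The data below are odd, and so are their solutions, by uniqueness.

\medskip\noindent
{\bf The case $b<-1$.} Take $m_0=\sin x$ on the circle and $m_0=xe^{-x^2}$ on the line. Then $|m_0|^{1/b}$ is integrable on $(0,1)$. Proposition \ref{prop-odd} with $K=G$ shows that $T<\infty$.

\medskip\noindent
{\bf The case $b>1$.} Take a nonzero odd $m_0$ which is supported in $[-1,1]$ and satisfies $m_0\le0$ on $(0,1)$. By \eqref{transport} and \eqref{odd-kernel}, we have $m\le0$ and $u\le0$ on $(0,\ell)$. So the support of $m$ stays in $[-1,1]$. Let $M(t)=-\int_0^\ell m\,dx>0$. Since $u_xm=\frac12(u^2-u_x^2)_x$ and $u$ vanishes at $0$ and $\ell$,
\[
M'=(b-1)\int_0^\ell u_xm\,dx=\frac{b-1}2\big(u_x(0,t)^2-u_x(\ell,t)^2\big).
\]
On the line, $u_x(\ell,t)=0$ and $|u_x(0,t)|=\int_0^1e^{-y}|m|\,dy\ge M/e$. On the circle,
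\[
|u_x(0,t)|=\int_0^1\frac{\sinh(\pi-y)}{\sinh\pi}|m|\,dy\ge\frac{\sinh(\pi-1)}{\sinh\pi}M,
\]
\[
|u_x(\pi,t)|=\int_0^1\frac{\sinh y}{\sinh\pi}|m|\,dy\le\frac{\sinh1}{\sinh\pi}M.
\]
In both cases $M'\ge cM^2$ for some $c>0$, and so $T<\infty$.

\medskip
Together with Section \ref{sec:6}, this completes the proof of Theorem \ref{thm-b}. \qed

\end{document}
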